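\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\oW}{\overline{W}}
\newcommand{\omu}{\overline{\mu}}

\begin{document}
\title{Joint densities of all 3-vertex graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the probabilities that a random triple of vertices of a graph spans zero, one, two or three edges, and let $S\subseteq\RR^4$ consist of the limits of these quadruples as the number of vertices grows. The projections of $S$ to the coordinate planes were found by Huang, Linial, Naves, Peled and Sudakov and by Glebov, Grzesik, Hu, Hubai, Kr\'al' and Volec. We determine the set $S$ itself. The main step is to find the minimum triangle density for a given edge density and degree variance. The method also proves Lo's conjecture on the number of cliques in graphs with a given minimum degree.
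\end{abstract}

\section{Introduction}

A basic question of extremal graph theory asks which densities of small subgraphs can occur together in a large graph. It is difficult already for two subgraphs. The minimum density of a clique for a given edge density was found only through the work of Razborov~\cite{Raz}, Nikiforov~\cite{Nik} and Reiher~\cite{Rei}. Much less is known in higher dimensions. Blekherman and Raymond~\cite{BR} recently described the lower boundary of the set of joint densities of $K_2$, $K_p$ and $K_q$, and they remark that no non-trivial three-dimensional set of this kind seems to have been computed completely.

The four graphs on three vertices give a natural three-dimensional instance. Huang, Linial, Naves, Peled and Sudakov~\cite{HLNPS1} found one planar projection of the corresponding set, and its triangle-free section. Glebov, Grzesik, Hu, Hubai, Kr\'al' and Volec~\cite{GGHHKV} found the other projections to coordinate planes and proposed describing the whole set. We give such a description.

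Some notation is needed to state it. Let $d_i(G)$ be the fraction of the triples of vertices of $G$ that span exactly $i$ edges. Let $S$ be the set of all limits of $(d_0(G_n),\ldots,d_3(G_n))$, where the order of $G_n$ tends to infinity. For a quadruple $(d_0,d_1,d_2,d_3)$, put
\begin{equation}\label{eq-ev}
e=\frac{d_1+2d_2+3d_3}{3}\qquad\mbox{and}\qquad v=\frac{d_0+d_3-1}{3}+e(1-e).
\end{equation}
For a point of $S$, these are the edge density and the variance of the normalized degrees. If $e\in[1/2,1)$ and $v\ge0$, let $k\ge1$ be the integer with $\frac{k}{k+1}\le e<\frac{k+1}{k+2}$, let
$$a_R(e)=\frac{1}{k+2}\left(1+\sqrt{1-\frac{(k+2)e}{k+1}}\right),$$
and let $a=a(e,v)$ be the largest number in $[1-e,a_R(e)]$ such that
$$ka(a+e-1)^2\le v(1-ka).$$
Define
\begin{equation}\label{eq-g}
g(e,v)=3kae-3k(k+1)a^2+k(k+1)(k+2)a^3.
\end{equation}
Also set $g(e,v)=0$ for $e<1/2$ and $g(1,v)=1$. We prove in Theorem~\ref{thm-main} that $(d_0,d_1,d_2,d_3)\in S$ if and only if the following three conditions hold.
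\begin{itemize}
\item[(S1)] The numbers $d_i$ are non-negative, their sum is one, and $v\ge0$.
\item[(S2)] $d_3\ge g(e,v)$ and $d_0\ge g(1-e,v)$.
\item[(S3)] There are $x,y,z\ge0$ with $x+y+z=1$ such that
$$1-e=x^2+2xy,\qquad d_0\le x^3+3x^2y,\qquad d_3\le(1-x)^3+3xz^2,$$
or the same holds with $e$ replaced by $1-e$ and with $d_0$ and $d_3$ interchanged.
\end{itemize}

The hardest part is the necessity of (S2), whose two extreme cases were known. When $a(e,v)=a_R(e)$, it is Razborov's theorem. When $v=0$, it follows from Chase's theorem~\cite{Cha} on triangles in graphs of bounded degree; see Chen, Gong, Lu, Tu and Yuan~\cite{CGLTY} for exact results on regular graphs. The extremal graphs for intermediate $v$ include the complements of those found in~\cite{GGHHKV} on the concave part of the boundary of the $(d_1,d_3)$ projection. Condition (S3) refines the upper bound of~\cite{HLNPS1,HLNPS2} on the pair $(d_0,d_3)$ by fixing the edge density. The sum $d_0+d_3$ was maximized for each edge density by Ahlswede and Katona~\cite{AK}, and its analogue for larger cliques is studied in~\cite{BGLMMV}.

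We derive (S2) from a lower bound on the triangle density in terms of the spectral radius of the complement. Its proof combines Razborov's variational method~\cite{Raz} with induction on neighborhoods, as used by Chase~\cite{Cha} and by Chao and Dong~\cite{CD}. Edges lying in many triangles need separate care, as they do in the work of Lo~\cite{Lo}. The new ingredients are averaging against a Perron eigenfunction and the observation that a graphon extremal for the variance problem satisfies the spectral hypothesis. No result of~\cite{GGHHKV} is used, and no computer is needed.

Sections~\ref{sec-limits} and~\ref{sec-known} contain notation and the results that we quote. Conditions (S2) and (S3) are established in Sections~\ref{sec-var} and~\ref{sec-thr}, and the description of $S$ is completed in Section~\ref{sec-S}. In Section~\ref{sec-cliques}, we prove Lo's conjecture~\cite{Lo}, which was known for minimum degree at most $4n/5$ and in several further cases. Section~\ref{sec-concl} comments on the boundary of $S$.

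\section{Graph limits and weights}
\label{sec-limits}

We use the standard theory of graph limits~\cite{Lov}. A \emph{graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$, and its complement is $\oW=1-W$. The set $S$ consists exactly of the quadruples $(d_0(W),\ldots,d_3(W))$ of densities in graphons. The space of graphons is compact in the cut metric, and all densities are continuous on it. The quantities in (\ref{eq-ev}) are the mean and the variance of the degree $d_W(x)=\int W(x,y)\dd y$.

Fix a graphon $W$. A \emph{weight} is a measure $\mu$ on $[0,1]$ with a bounded non-negative density. A non-zero weight, normalized to have mass one, turns $W$ into another graphon. Put
$$t_r(\mu)=\int\prod_{1\le i<j\le r}W(x_i,x_j)\dd\mu(x_1)\cdots\dd\mu(x_r),$$
so that $t_1(\mu)$ is the total mass. The \emph{neighborhood} and the \emph{non-neighborhood} of $x$ are the weights $\mu_x=W(x,\cdot)\mu$ and $\omu_x=\mu-\mu_x$. We write $\mu_{xy}$ for $(\mu_x)_y$.

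The weights $\nu\le\mu$ form a weakly compact set, identified with the functions in $L^2(\mu)$ with values in $[0,1]$. Every integral of a bounded function against a power of $\nu$ is continuous on this set. Hence the minima over such weights that we take below are attained. For a functional $\Phi$, the function $\partial_x\Phi$ is defined by
$$\left.\frac{\mathrm d}{\mathrm d\varepsilon}\Phi\bigl((1+\varepsilon f)\mu\bigr)\right|_{\varepsilon=0}=\int f(x)\,\partial_x\Phi\dd\mu(x)\qquad\mbox{for bounded $f$.}$$
For example, $\partial_xt_r=r\,t_{r-1}(\mu_x)$.

Let $T=T_\mu$ be the operator $Tf(x)=\int f\dd\omu_x$ on $L^2(\mu)$, and let $\rho(\mu)$ be its norm. This operator is compact and self-adjoint with a non-negative kernel. So if $\rho(\mu)>0$, there is a bounded function $\varphi\ge0$ with $\int\varphi\dd\mu=1$ and $T\varphi=\rho(\mu)\varphi$ everywhere. We call it a \emph{Perron function}. Note that $\nu\le\mu$ implies $\rho(\nu)\le\rho(\mu)$. Put
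$$D(\mu)=\int(1-T1)\dd\mu=t_1-t_1^2+t_2.$$
If $\rho(\mu)\le1$, then $D(\mu)\ge0$.

For an integer $k\ge0$, define the functionals
\begin{align*}
A_k&=t_1-k,\\
B_k&=t_2-2kt_1+k(k+1),\\
C_k&=t_3-3kt_2+3k(k+1)t_1-k(k+1)(k+2).
\end{align*}
Thus $A_k$, $B_k/2$ and $C_k/6$ are the coefficients of $\xi$, $\xi^2$ and $\xi^3$ in the series $(1+\xi)^{-k}\sum_{r\ge0}t_r\xi^r/r!$, where $t_0=1$. Direct expansion gives
\begin{gather}
B_k=A_kA_{k+1}+D,\qquad C_{k-1}=C_k+3B_k,\label{eq-BC}\\
\partial_xB_k=2A_k(\mu_x),\qquad\partial_xC_k=3B_k(\mu_x),\label{eq-der}\\
\int B_k(\mu_x)\dd\mu(x)=C_k(\mu)+kB_{k+1}(\mu).\label{eq-int}
\end{gather}

A set $X$ is \emph{independent} if $W=0$ almost everywhere on $X^2$ with respect to $\mu$. It is a \emph{unit part} if, in addition, $\mu(X)=1$ and $W=1$ almost everywhere between $X$ and its complement. Removing a unit part divides $\sum t_r\xi^r/r!$ by $1+\xi$. Therefore, if $\mu$ has $k$ disjoint unit parts, then $A_k$, $B_k$ and $C_k$ are the values of $t_1$, $t_2$ and $t_3$ on the rest.

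If $\rho(\mu)\le1$, then every independent set $X$ with $\mu(X)\ge1$ is a unit part. Indeed, the Rayleigh quotient of $1_X$ is $\mu(X)$, so $\mu(X)=1$ and $T1_X=1_X$.

\section{Clique densities}
\label{sec-known}

We state the known results that we need in the language of weights. The conditions $A_\ell=z\in[0,1]$ and $B_\ell=0$ say that $t_1$ and $t_2$ are the same as in a complete multipartite graph with $\ell$ parts of mass one and one part of mass $z$.

\begin{theorem}[Razborov~\cite{Raz}, Nikiforov~\cite{Nik}, Reiher~\cite{Rei}]
\label{thm-raz}
Let $\ell\ge1$ and $r\ge3$. If $A_\ell(\mu)=z\in[0,1]$ and $B_\ell(\mu)=0$, then
$$\frac{t_r(\mu)}{r!}\ge\binom{\ell}{r}+z\binom{\ell}{r-1}.$$
For $r=3$, this says that $C_{\ell-1}(\mu)\ge0$.
\end{theorem}

\begin{theorem}[Pikhurko and Razborov~\cite{PR}]
\label{thm-pr}
If equality holds in Theorem~\ref{thm-raz} for $r=3$, then $\mu$ has $\ell-1$ disjoint unit parts, and $t_3=0$ on the rest.
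\end{theorem}

The cases $r\ge4$ of Theorem~\ref{thm-raz} and the next theorem are used only in Section~\ref{sec-cliques}.

\begin{theorem}[Lov\'asz and Simonovits~\cite{LS}]
\label{thm-ls}
Let $r\ge3$ be an integer and $u\ge r-1$ a real number. If $t_2\ge(1-1/u)t_1^2$, then $t_r/r!\ge\binom{u}{r}(t_1/u)^r$.
\end{theorem}

\section{Triangle density vs.~degree variance}
\label{sec-var}

In this section, we show that every graphon satisfies $d_3\ge g(e,v)$. We first prove the inequality $C_k\ge0$ under a spectral hypothesis. We then show that this hypothesis holds for a graphon minimizing $d_3-g(e,v)$.

\subsection{The spectral bound}

Call a weight $\mu$ \emph{$k$-admissible} if $\rho(\mu)\le1$ and $B_{k+1}(\mu)\le0$. By (\ref{eq-BC}), such a weight satisfies $A_{k+1}\in[0,1]$ and $D\le1/4$. In particular $D<t_1$, and so $\rho(\mu)>0$.

The first lemma shows that the inequality that we aim for implies a stronger form of itself.

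\begin{lemma}
\label{lm-heavy}
Let $k\ge0$, and suppose that $C_k\ge0$ for all $k$-admissible weights. Let $\mu$ be $k$-admissible, and let $\eta:[0,1]\to[0,1]$ be a measurable function such that $D(\nu)\ge\int\eta\dd\nu$ for every $\nu\le\mu$. Then
$$C_k(\mu)\ge3\int\eta(x)A_{k+1}(\mu_x)\dd\mu(x).$$
If equality holds, then $A_{k+1}(\mu_x)\le0$ for $\mu$-almost every $x$.
\end{lemma}

\begin{proof}
Among the $k$-admissible weights $\nu\le\mu$, choose one minimizing
$$\Theta(\nu)=C_k(\nu)-3\int\eta(x)A_{k+1}(\nu_x)\dd\nu(x).$$
Put $h(x)=A_{k+1}(\nu_x)$ and $X=\{x:h(x)>0\}$. By (\ref{eq-BC}) and (\ref{eq-der}), every $x\in X$ satisfies
\begin{align*}
\tfrac13\partial_x\Theta&=B_k(\nu_x)-\eta(x)h(x)-\int\eta\dd\nu_x\\
&=h(x)\bigl(h(x)+1-\eta(x)\bigr)+D(\nu_x)-\int\eta\dd\nu_x\;\ge\;h(x)^2>0,
\end{align*}
and also $\partial_xB_{k+1}=2h(x)>0$. If $\nu(X)>0$, then for small $\varepsilon>0$ the weight $(1-\varepsilon1_X)\nu$ is $k$-admissible and has a smaller value of $\Theta$. Hence $\nu(X)=0$, and so $\Theta(\mu)\ge\Theta(\nu)\ge C_k(\nu)\ge0$. If $\Theta(\mu)=0$, then we may take $\nu=\mu$, which gives the last assertion.
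\end{proof}

\begin{theorem}
\label{thm-spec}
Let $k\ge0$. Every $k$-admissible weight $\mu$ satisfies $C_k(\mu)\ge0$. If equality holds, then $\mu$ has $k$ disjoint unit parts, and $t_3=0$ on the rest.
\end{theorem}

\begin{proof}
We use induction on $k$. The case $k=0$ is trivial because $C_0=t_3$, so let $k\ge1$.

To prove the inequality, we may assume that $\mu$ minimizes $C_k$ among the $k$-admissible weights $\nu\le\mu$. Once the inequality is proved, every $k$-admissible weight with $C_k=0$ has this property too. If $B_{k+1}(\mu)=0$, both assertions follow from Theorems~\ref{thm-raz} and~\ref{thm-pr}. Assume that $B_{k+1}(\mu)<0$. Then every small decrease of $\mu$ is $k$-admissible, so (\ref{eq-der}) gives
$$\chi(x):=-B_k(\mu_x)\ge0$$
for almost every $x$. In other words, almost every $\mu_x$ is $(k-1)$-admissible.

Put $h(x,y)=A_k(\mu_{xy})$. Expanding $C_k(\mu_x)=C_k(\mu-\omu_x)$ in powers of $\omu_x$, we get
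$$C_k(\mu_x)=C_k(\mu)+3T\chi(x)+3\iint W(y,z)h(y,z)\dd\omu_x(y)\dd\omu_x(z)-t_3(\omu_x).$$
Since $C_k(\mu_x)=C_{k-1}(\mu_x)+3\chi(x)$ and $t_3(\omu_x)\ge0$, it follows that
$$C_k(\mu)\ge C_{k-1}(\mu_x)+3\bigl(\chi(x)-T\chi(x)\bigr)-3\iint W(y,z)h(y,z)\dd\omu_x(y)\dd\omu_x(z).$$
Let $\varphi$ be a Perron function, and define
$$U(y,z)=\int\oW(x,y)\oW(x,z)\varphi(x)\dd\mu(x).$$
We multiply the last inequality by $\varphi(x)$ and integrate. As $\int\varphi(\chi-T\chi)\dd\mu=(1-\rho(\mu))\int\varphi\chi\dd\mu\ge0$, we obtain
\begin{equation}\label{eq-avg}
C_k(\mu)\ge\int\varphi(x)C_{k-1}(\mu_x)\dd\mu(x)-3\iint WUh\dd\mu\dd\mu.
\end{equation}

We bound the first term using Lemma~\ref{lm-heavy}. Let $P=\{y:\varphi(y)>0\}$. Note that $U(x,y)\le T\varphi(y)\le\varphi(y)$, so the symmetric function $U$ vanishes outside $P^2$. Define $\eta_x(y)=U(x,y)/\varphi(y)$ if $y\in P$ and $h(x,y)>0$, and $\eta_x(y)=0$ otherwise. Then $0\le\eta_x\le1$.

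Let $\nu\le\mu_x$. The inequality $\varphi(y)/\varphi(z)+\varphi(z)/\varphi(y)\ge2$ gives
\begin{align*}
\iint_{P^2}\oW\dd\nu\dd\nu&\le\int_P\frac{1}{\varphi(y)}\int\oW(y,z)\varphi(z)\dd\mu_x(z)\dd\nu(y)\\
&=\int_P\frac{T\varphi(y)-U(x,y)}{\varphi(y)}\dd\nu(y)\;\le\;\int_P(1-\eta_x)\dd\nu.
\end{align*}
That is, $D(\nu|_P)\ge\int\eta_x\dd\nu$. Since $T\varphi=0$ outside $P$, the kernel $\oW$ vanishes almost everywhere between $P$ and its complement $P^c$. Hence $D(\nu)=D(\nu|_P)+D(\nu|_{P^c})\ge\int\eta_x\dd\nu$.

By induction, Lemma~\ref{lm-heavy} applies with $k-1$, $\mu_x$ and $\eta_x$. Writing $h^+=\max\{h,0\}$, we get for almost every $x$ that
\begin{equation}\label{eq-link}
C_{k-1}(\mu_x)\ge3\int_PW(x,y)\frac{U(x,y)}{\varphi(y)}h^+(x,y)\dd\mu(y).
\end{equation}
The function $WUh^+$ is symmetric and non-negative. Therefore
$$\int\varphi(x)C_{k-1}(\mu_x)\dd\mu(x)\ge3\iint_{P^2}WUh^+\frac{\varphi(x)}{\varphi(y)}\dd\mu\dd\mu\ge3\iint WUh^+\dd\mu\dd\mu.$$
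Together with (\ref{eq-avg}), this yields
\begin{equation}\label{eq-final}
C_k(\mu)\ge3\iint WU(h^+-h)\dd\mu\dd\mu\ge0.
\end{equation}

Suppose now that $C_k(\mu)=0$. It is enough to find an independent set of mass at least one. Such a set is a unit part, and its removal leaves a $(k-1)$-admissible weight with $C_{k-1}=0$, to which induction applies.

Equality holds in (\ref{eq-link}) for almost every $x\in P$. For such $x$, Lemma~\ref{lm-heavy} gives $h(x,y)\le0$ for $\mu_x$-almost every $y$, and hence $C_{k-1}(\mu_x)=0$. If $k\ge2$, then $\mu_x$ has a unit part by induction. The points $y$ of this part with $W(x,y)>0$ form the required set.

Let $k=1$. Then $t_3(\mu_x)=0$ for almost every $x\in P$. Thus $t_2(\mu_{xy})=0$ and $h(x,y)\le0$ for almost every pair with $WU>0$, and (\ref{eq-final}) forces $h(x,y)=0$ for these pairs. If they form a non-null set, then some $\mu_{xy}$ has $t_1=1$ and $t_2=0$. The set where its density is positive is as required.

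Otherwise $\int\varphi(x)t_2(\omu_x)\dd\mu(x)=\iint WU\dd\mu\dd\mu=0$, so $t_2(\omu_x)=0$ for almost every $x\in P$. We have $\rho(\mu)=1$. If not, then $(1+\varepsilon)\mu$ would be $1$-admissible for small $\varepsilon>0$, while the derivative of $C_1$ in this direction is $3B_2(\mu)<0$ by (\ref{eq-der}) and (\ref{eq-int}). Consequently $\int\varphi(x)t_1(\omu_x)\dd\mu(x)=\int T\varphi\dd\mu=1$. So some $\omu_x$ has $t_1\ge1$ and $t_2=0$, and we finish in the same way.
\end{proof}

\subsection{The variance bound}

We begin with the extremal graphons. Let $k\ge1$ and $\frac{k}{k+1}\le e\le\frac{k+1}{k+2}$. Denote the right side of (\ref{eq-g}) by $\gamma(e,a)$. If $W$ has edge density $e$ and $\mu$ is the Lebesgue measure divided by $a$, then
\begin{equation}\label{eq-scale}
\begin{gathered}
a^3C_k(\mu)=d_3(W)-\gamma(e,a),\\
a^2B_{k+1}(\mu)=e-2(k+1)a+(k+1)(k+2)a^2=\frac{1}{3k}\frac{\partial\gamma}{\partial a}.
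\end{gathered}
\end{equation}
The quadratic polynomial in $a$ here has $a_R(e)$ as its larger root. It is non-positive at $a=1-e$ and non-negative at $a=\frac1{k+1}$, and
$$\frac1{k+2}\le1-e\le a_R(e)\le\frac1{k+1}.$$
At both ends of the range of $e$, we have $a_R(e)=1-e$, and $\gamma(e,1-e)$ is the triangle density of a Tur\'an graph. For the other $e$, the quadratic is negative on $[1-e,a_R(e))$. It follows that $g$ is continuous and is non-increasing in $v$. Its least value for a given $e$ is Razborov's bound $g_R(e):=\gamma(e,a_R(e))$.

For $a\in[1-e,a_R(e)]$, define a graphon $W_{e,a}$ as follows. It has $k$ independent sets of measure $a$, each joined completely to all other vertices. The rest has measure $n_0=1-ka$ and consists of two independent sets of equal measure. The density between these two sets is the constant that makes the edge density equal to $e$. This is possible because the rest has to contribute $e-1+ka^2+n_0^2$ to the edge density, and the two bounds on $a$ say that
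$$0\le n_0(n_0-a)\le e-1+ka^2+n_0^2\le2a(n_0-a)\le n_0^2/2.$$
The graphon $W_{e,a}$ has triangle density $\gamma(e,a)$ by (\ref{eq-scale}). Its degree is $1-a$ on the $k$ sets and is constant on the rest, so its degree variance is
\begin{equation}\label{eq-va}
v=\frac{ka(a+e-1)^2}{1-ka}.
\end{equation}
This is strictly increasing in $a$. Hence $W_{e,a}$ satisfies $d_3=g(e,v)$.

\begin{theorem}
\label{thm-var}
Every graphon $W$ with edge density $e$ and degree variance $v$ satisfies $d_3(W)\ge g(e,v)$. If equality holds, $e\in[1/2,1)$ and $a=a(e,v)<a_R(e)$, then $W$ consists of $k$ independent sets of measure $a$, each joined completely to all other vertices, and a regular triangle-free graphon on the rest.
\end{theorem}

\begin{proof}
The cases $e<1/2$ and $e=1$ are trivial. Fix $k\ge1$, and let $W$ minimize $d_3-g(e,v)$ among the graphons with $\frac{k}{k+1}\le e\le\frac{k+1}{k+2}$. The minimum is at most zero. Let $a=a(e,v)$, and let $\mu$ be the Lebesgue measure divided by $a$. By (\ref{eq-scale}), $C_k(\mu)\le0$. If $a=a_R(e)$, then $C_k(\mu)=0$ by Theorem~\ref{thm-raz}. So assume that $a<a_R(e)$. Then $B_{k+1}(\mu)<0$ and (\ref{eq-va}) holds. We claim that $\rho(\mu)\le1$.

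If $v=0$, then $a=1-e$ and $T1=1$, so the claim holds. Let $v>0$, so that $1-e<a<a_R(e)$. For a weight $\nu$, put $\delta_\nu=1-T_\nu1$ and
$$Q(\nu)=A_k(\nu)\int\delta_\nu^2\dd\nu-D(\nu)^2.$$
Write $\delta=\delta_\mu$ and $m=A_k(\mu)\in[1,2]$. We have $D(\mu)=(a+e-1)/a^2>0$ and $\int\delta^2\dd\mu=(v+(a+e-1)^2)/a^3$. So (\ref{eq-va}) is equivalent to $Q(\mu)=0$, and there is $b>0$ with
\begin{equation}\label{eq-mom}
\int\delta\dd\mu=mb\qquad\mbox{and}\qquad\int\delta^2\dd\mu=mb^2.
\end{equation}
For the same reason, if $\nu$ is close to $\mu$ and $Q(\nu)=0$, then the graphon obtained by normalizing $\nu$ has $a(e,v)=1/t_1(\nu)$ and $d_3-g(e,v)=C_k(\nu)/t_1(\nu)^3$. Thus $\mu$ is a local minimum of $C_k/t_1^3$ subject to $Q=0$.

At $\mu$, we have $\partial_x\int\delta_\nu^2\dd\nu=\delta(x)^2-2T\delta(x)$ and $\partial_xD=2\delta(x)-1$. Hence $\partial_xQ=mq(x)$, where
$$q=\delta^2-4b\delta-2T\delta+b(b+2).$$
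By (\ref{eq-mom}) and $\int T\delta\dd\mu=\int\delta(1-\delta)\dd\mu$, we get $\int q\dd\mu=kb(b+2)>0$. So the constraint is non-degenerate. The method of Lagrange multipliers, applied to the families $(1+\varepsilon f+\varepsilon')\mu$ with $f$ bounded, gives a real $\omega$ such that
\begin{equation}\label{eq-lag}
B_k(\mu_x)-\frac{C_k(\mu)}{t_1(\mu)}=-\omega q(x)
\end{equation}
for almost every $x$. Integrating and using (\ref{eq-int}), we find that $B_{k+1}(\mu)=-\omega b(b+2)$. In particular, $\omega>0$.

Next, $A_k(\mu_x)=m-1+\delta(x)$. Also $D(\mu_x)\ge\int\delta\dd\mu_x=D(\mu)-T\delta(x)$, because $\delta_{\mu_x}\ge\delta$. Therefore (\ref{eq-BC}) gives
$$B_k(\mu_x)-B_{k+1}(\mu)\ge\delta(x)^2+(2m-3)\delta(x)-T\delta(x).$$
Combining this with (\ref{eq-lag}) and $C_k(\mu)\le0$, we get almost everywhere
$$(1+\omega)\delta^2+(2m-3-4\omega b)\delta-(1+2\omega)T\delta\le0.$$
Integrate this against a Perron function $\varphi$, and put $s=1-\rho(\mu)$. Since $\int\varphi\delta\dd\mu=s$, $\int\varphi\,T\delta\dd\mu=s(1-s)$ and $\int\varphi\delta^2\dd\mu\ge s^2$, we obtain
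$$s\bigl((2+3\omega)s+2(m-2)-2\omega-4\omega b\bigr)\le0.$$
If $s<0$, both factors would be negative. So $s\ge0$, which proves the claim.

The weight $\mu$ is therefore $k$-admissible, and Theorem~\ref{thm-spec} gives $C_k(\mu)=0$. Hence the minimum is zero.

Every graphon attaining equality is now a minimizer. If it has $a<a_R(e)$, then the argument above and Theorem~\ref{thm-spec} provide $k$ unit parts and a triangle-free rest of mass $m$. The function $\delta$ vanishes on the unit parts. So $Q(\mu)=0$, which is equivalent to (\ref{eq-va}) also when $v=0$, is the equality case of the Cauchy--Schwarz inequality on the rest. Thus $\delta$ is constant there.
\end{proof}

\section{Triangle vs.~co-triangle density}
\label{sec-thr}

In this section, we prove that (S3) is necessary. For $x,y,z\ge0$ with $x+y+z=1$, let $V_{x,y,z}$ be the following graphon. It has an independent set of measure $x$ and a clique of measure $y$ with no edges between them, and a set of measure $z$ joined to all vertices. Its densities are
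$$e=1-x^2-2xy,\qquad d_0=x^3+3x^2y,\qquad d_3=(1-x)^3+3xz^2.$$

For a fixed $e\in(0,1)$, these graphons form a path parametrized by $x\in[1-\sqrt e,\sqrt{1-e}]$. It starts at the \emph{quasi-clique}, which is a clique together with isolated vertices. It ends at the \emph{quasi-star}, which is the complement of a graphon of that type. Along the path, $y'=-1-y/x$ and $z'=y/x$, so
\begin{equation}\label{eq-mono}
d_0'=3xy\ge0\qquad\mbox{and}\qquad d_3'=-3y^2\le0.
\end{equation}
The complements of the graphons $V_{x,y,z}$ with edge density $1-e$ form a second path with the same ends. We call these two the \emph{threshold paths} for $e$. By (\ref{eq-mono}), no graphon on a threshold path exceeds another graphon on the same path strictly in both $d_0$ and $d_3$.

\begin{lemma}
\label{lm-thr}
For every graphon $W$, there is a graphon $V$ with the same edge density such that $d_0(V)\ge d_0(W)$, $d_3(V)\ge d_3(W)$, and $V$ or its complement is of the form $V_{x,y,z}$.
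\end{lemma}

\begin{proof}
By shifting~\cite[Section~2]{HLNPS2}, every graph can be turned into a threshold graph with the same numbers of vertices and edges, without decreasing the number of triangles or of independent triples. A threshold graph has a vertex ordering in which each vertex is adjacent to all or none of the earlier ones. The parameters $(x,y,z)$ range over a compact set. So it suffices to prove the lemma for $W(x,y)=f(\max\{x,y\})$, where $f:[0,1]\to\{0,1\}$ has finitely many jumps, say $N$.

Put $F(y)=\int_y^1f$. Then
$$e=2\int_0^1F(y)\dd y,\qquad d_3=3\int_0^1F(y)^2\dd y,\qquad d_0=3\int_0^1(1-y-F(y))^2\dd y.$$
Hence $e$ and $d_0-d_3$ are determined by $\int F$ and $\int yF$. Among the functions with at most $N$ jumps and the same values of these two integrals, let $f$ maximize $\int F^2$. This choice preserves $e$ and decreases neither $d_0$ nor $d_3$. If $f$ has at most two jumps, then its graphon is $V_{x,y,z}$ or the complement of one, and we are done.

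Otherwise, let $0<y_1<y_2<y_3<1$ be the first three jumps. Up to the next jump, or up to $1$ if there is none, we have $F=L\pm G$, where $L$ is affine and
$$G(y)=(y_1-y)^+-(y_2-y)^++(y_3-y)^+.$$
A small movement of $y_1,y_2,y_3$ changes neither $L$ nor the remaining part of $F$. We compute
\begin{gather*}
\int G=\frac{y_1^2-y_2^2+y_3^2}{2},\qquad\int yG=\frac{y_1^3-y_2^3+y_3^3}{6},\\
\int G^2=2\int yG-R,\qquad\mbox{where }R=(y_2^2-y_1^2)(y_3-y_2).
\end{gather*}
Move the three jumps according to the equations
$$y_1\dot y_1=y_3-y_2,\qquad y_2\dot y_2=y_3-y_1,\qquad y_3\dot y_3=y_2-y_1.$$
This preserves $\int G$ and $\int yG$, and hence $\int F$, $\int yF$ and $\int F^2+R$. So $R$ must have a local minimum at the initial position. However,
$$\frac{\mathrm d}{\mathrm dt}(y_3-y_2)=-\frac{(y_3-y_2)(y_2+y_3-y_1)}{y_2y_3}<0$$
and
$$\dot R=\frac{(y_2-y_1)^2(y_3-y_2)}{y_2y_3}\,(y_3-y_2-y_1).$$
Since $\dot y_1>0$, the factor $y_3-y_2-y_1$ is strictly decreasing. Thus $\dot R$ can vanish only by changing sign from positive to negative, and $R$ has no local minimum. This is a contradiction.
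\end{proof}

\section{The set $S$}
\label{sec-S}

It remains to realize every point allowed by our inequalities. As in~\cite{GGHHKV}, we do this by a topological argument, which we apply to each edge density separately.

\begin{theorem}
\label{thm-main}
The set $S$ consists exactly of the quadruples $(d_0,d_1,d_2,d_3)$ that satisfy {\rm(S1)}, {\rm(S2)} and {\rm(S3)}.
\end{theorem}

\begin{proof}
Every point of $S$ satisfies (S1), since $v$ is a variance. It satisfies (S2) by Theorem~\ref{thm-var} applied to a graphon and to its complement, and (S3) by Lemma~\ref{lm-thr}.

Conversely, let a quadruple $p$ satisfy the three conditions. The conditions are invariant under complementation and the case $e=0$ is trivial, so we assume that $0<e\le1/2$. Suppose that $p\notin S$. We work in the plane of quadruples with sum one and with this value of $e$, using $(d_0,d_3)$ as coordinates. In this plane,
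$$d_1=2-3e-2d_0+d_3\qquad\mbox{and}\qquad d_2=3e-1+d_0-2d_3.$$
The \emph{upper ray} and the \emph{lower ray} consist of the points $p+(\varepsilon,\varepsilon)$ with $\varepsilon>0$ and with $\varepsilon<0$, respectively.

Let $W_-$ be the complete bipartite graphon with edge density $e$. It has $d_1=d_3=0$. Let $W_+$ be the disjoint union of cliques whose complement has edge density $1-e$ and is extremal in Theorem~\ref{thm-raz}. It has $d_2=0$ and $d_0=g_R(1-e)$. We have
$$2(d_3-d_0)=d_1+d_3+3e-2=3e-1-d_0-d_2.$$
The point $p$ satisfies $d_1,d_2,d_3\ge0$ and $d_0\ge g_R(1-e)$, and it is the image of neither $W_-$ nor $W_+$. So its value of $d_3-d_0$ lies strictly between those of $W_-$ and $W_+$. That is, the line formed by $p$ and the two rays separates the images of $W_-$ and $W_+$. We join $W_-$ to $W_+$ by two paths of graphons with edge density $e$.

\emph{The first path.} A disjoint union of cliques of measures $x_1\ge\cdots\ge x_j$ can be deformed to a quasi-clique through unions of cliques and isolated vertices with the same edge density. For $\theta\in[0,1]$, take the measures
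$$\Bigl(x_1^2+\theta\sum_{i\ge2}x_i^2\Bigr)^{1/2},\quad x_2\sqrt{1-\theta},\quad\ldots,\quad x_j\sqrt{1-\theta}.$$
Their sum is concave in $\theta$ and has a non-positive derivative at zero, so it never exceeds one.

Applied to the complement of $W_-$, this deformation leads from $W_-$ to the quasi-star with $d_1=0$ throughout. We continue to the quasi-clique along a threshold path containing a graphon that witnesses (S3) for $p$. We then reverse the deformation of $W_+$, keeping $d_2=0$. Every point of the lower ray has $d_1>0$ and $d_2>0$, and is strictly smaller than the witness in both $d_0$ and $d_3$. Hence the image of the first path avoids the lower ray.

\emph{The second path.} This path has four pieces.
\begin{enumerate}
\item Make the two sides of $W_-$ equal, lowering the constant density between them so that $e$ is preserved. Here $d_3=0$.
\item Interpolate linearly between the resulting regular graphon and the regular graphon $1-W_{1-e,e}$. Here $v=0$.
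\item Follow $1-W_{1-e,a}$ as $a$ grows from $e$ to $a_R(1-e)$. Here $d_0=g(1-e,v)$.
\item In $W_{1-e,a}$ with $a=a_R(1-e)$, change the measures of the two sides of the bipartite rest to $a$ and $n_0-a$, raising the density between them to one so that the edge density is preserved. Nothing needs to be done if $n_0=a$. The complements have $d_0=g_R(1-e)$ and end at $W_+$.
\end{enumerate}
Every point of the upper ray has $d_3>0$ and $v>0$. It also has $d_0>g(1-e,v)\ge g_R(1-e)$, because $g$ is non-increasing in $v$. Hence the image of the second path avoids the upper ray.

All the graphons used are step functions whose steps are finitely many intervals. Where two pieces meet, the two graphons may differ by a reordering of intervals. A reordering can be carried out continuously in $L^1$, with no change of densities, by sliding one interval at a time through its neighbor. So the two paths form a closed curve in the set of graphons with edge density $e$.

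The image of this curve avoids $p$ and has winding number $\pm1$ around it, since each of the two paths crosses the line while avoiding a different ray. But the graphons with edge density $e$ form a convex set, so the curve can be contracted within it. The image of the contraction must contain $p$, contradicting $p\notin S$.
\end{proof}

\section{Larger cliques}
\label{sec-cliques}

We now extend Theorem~\ref{thm-spec} to cliques of every order and deduce Lo's conjecture.

\begin{lemma}
\label{lm-secant}
Let $3\le r\le k+1$. If $\rho(\nu)\le1$ and $B_k(\nu)>0$, then
$$\frac{t_r(\nu)}{r!}>\binom kr+A_k(\nu)\binom{k}{r-1}.$$
\end{lemma}

\begin{proof}
Suppose that $A_k(\nu)\in[0,1]$. Multiply $W$ by the factor $\theta\in(0,1)$ that makes $B_k$ zero. Theorem~\ref{thm-raz} shows that $\theta^{\binom r2}t_r(\nu)/r!$ is at least the right side. This suffices unless the right side is zero. In that case $r=k+1$, $t_1=k$ and $t_2>k(k-1)$, so $t_r(\nu)>0$ by Theorem~\ref{thm-ls}.

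Suppose now that $u=t_1(\nu)\notin[k,k+1]$. Let $\psi(u)=\binom ur$ for $u\ge r-1$ and $\psi(u)=0$ otherwise. Since $D(\nu)\ge0$ means that $t_2\ge u(u-1)$, Theorem~\ref{thm-ls} gives $t_r(\nu)/r!\ge\psi(u)$. The function $\psi$ is convex, and it is strictly convex on $[k,k+1]$. The right side is the value at $u$ of its secant through $k$ and $k+1$, so it is smaller than $\psi(u)$.
\end{proof}

\begin{theorem}
\label{thm-cliques}
Let $3\le r\le k+2$. Every $k$-admissible weight $\mu$ satisfies
$$\frac{t_r(\mu)}{r!}\ge L_{k,r}(\mu):=\binom kr+\binom k{r-1}A_k(\mu)+\frac12\binom k{r-2}B_k(\mu).$$
If equality holds and $B_{k+1}(\mu)<0$, then $C_k(\mu)=0$.
\end{theorem}

\begin{proof}
We use induction on $r$. For $r=3$, the difference of the two sides is $C_k(\mu)/6$, and Theorem~\ref{thm-spec} applies. Let $r\ge4$. As in the proof of that theorem, we may assume that $\mu$ minimizes $t_r/r!-L_{k,r}$ among the $k$-admissible weights $\nu\le\mu$. If $B_{k+1}(\mu)=0$, then $B_k=2A_{k+1}$, and the inequality is Theorem~\ref{thm-raz} with $\ell=k+1$. Otherwise, minimality gives
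$$\frac{t_{r-1}(\mu_x)}{(r-1)!}\le\binom k{r-1}+\binom k{r-2}A_k(\mu_x)$$
for almost every $x$. By Lemma~\ref{lm-secant}, almost every $\mu_x$ is $(k-1)$-admissible. Induction yields
$$\frac{t_r(\mu)}{(r-1)!}\ge\int L_{k-1,r-1}(\mu_x)\dd\mu(x).$$

The number $L_{k,r}(\mu)$ is the coefficient of $\xi^r$ in $(1+\xi)^k\Pi(\xi)$, where $\Pi(\xi)=1+A_k(\mu)\xi+B_k(\mu)\xi^2/2$. Comparing coefficients, with the help of (\ref{eq-BC}) and (\ref{eq-int}), we get
$$\int\Bigl(1+A_{k-1}(\mu_x)\xi+\tfrac12B_{k-1}(\mu_x)\xi^2\Bigr)\dd\mu(x)=k\Pi(\xi)+(1+\xi)\Pi'(\xi)+\tfrac12C_k(\mu)\xi^2.$$
Multiply by $(1+\xi)^{k-1}$ and take the coefficient of $\xi^{r-1}$. This gives
$$\int L_{k-1,r-1}(\mu_x)\dd\mu(x)=rL_{k,r}(\mu)+\frac12\binom{k-1}{r-3}C_k(\mu).$$
Both assertions follow, because $C_k(\mu)\ge0$ and $\binom{k-1}{r-3}>0$.
\end{proof}

The next statement is the conjecture from~\cite{Lo}; for $r>k+2$, the conjectured bound is zero.

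\begin{corollary}
Let $G$ be an $n$-vertex graph with minimum degree $(1-\beta)n$, where $0<\beta<1$. Put $k=\lceil1/\beta\rceil-2$ and $m=1/\beta-k$, and let $3\le r\le k+2$. Then $G$ has at least
$$\left(\binom kr+m\binom k{r-1}+\frac{m(m-1)}2\binom k{r-2}\right)(\beta n)^r$$
copies of $K_r$. Equality holds if and only if $G$ is regular and is the join of $k$ independent sets of size $\beta n$ and a triangle-free graph.
\end{corollary}

\begin{proof}
Let $W$ be the step graphon of $G$, and let $\mu$ be the Lebesgue measure divided by $\beta$. Then $T1\le1$, so $\rho(\mu)\le1$. Moreover, $A_k(\mu)=m\in(1,2]$, and $G$ has $(\beta n)^rt_r(\mu)/r!$ copies of $K_r$. Denote the expression in the large parentheses by $\Lambda$.

If $B_{k+1}(\mu)>0$, then Lemma~\ref{lm-secant}, applied with $k+1$ in place of $k$, gives
$$\frac{t_r(\mu)}{r!}>\binom kr+m\binom k{r-1}+(m-1)\binom k{r-2}\ge\Lambda.$$
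Otherwise, Theorem~\ref{thm-cliques} and (\ref{eq-BC}) give $t_r(\mu)/r!\ge\Lambda+\frac12\binom k{r-2}D(\mu)\ge\Lambda$.

Suppose that equality holds. Then $D(\mu)=0$, so $G$ is regular. The case $m=2$, in which $G$ is a Tur\'an graph, is settled in~\cite{Lo}. If $m<2$, then $B_{k+1}(\mu)=(m-1)(m-2)<0$. Hence $C_k(\mu)=0$ by Theorem~\ref{thm-cliques}, and Theorem~\ref{thm-spec} gives the stated structure. Conversely, a graph with this structure has $t_r/r!=L_{k,r}=\Lambda$.
\end{proof}

\section{Boundary of the set $S$}
\label{sec-concl}

We finish with the structure of the graphons on the boundary of $S$. By Theorem~\ref{thm-main}, each boundary point attains equality in one of the inequalities in (S1)--(S3). The faces given by (S1) correspond to regular graphons and to graphons avoiding one of the four $3$-vertex graphs.

The face $d_3=g(e,v)$ with $1/2<e<1$ has two parts. Where $a(e,v)=a_R(e)$, the graphons are those of Pikhurko and Razborov~\cite{PR}, and their triangle-free part need not be regular. Where $a(e,v)<a_R(e)$, Theorem~\ref{thm-var} shows that the triangle-free part must be regular. As $v$ decreases to zero, the independent sets shrink from measure $a_R(e)$ to measure $1-e$, and we arrive at the extremal graphs of Lo's conjecture. The face $d_0=g(1-e,v)$ is obtained by taking complements.

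Finally, consider the points of $S$ at which $d_0$ and $d_3$ cannot both be increased, nor one increased with the other kept, for the same edge density. By Lemma~\ref{lm-thr}, each of them is attained by a threshold graphon with at most three parts. We have not determined whether other graphons attain these points as well.

\end{document}
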